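# The Kazhdan–Lusztig correspondence at every rational level above the critical level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be any simple Lie algebra and let $k+h^\vee$ be any positive rational number. We prove that the projective ordinary modules of the universal affine vertex algebra $V^k(\mathfrak g)$ form a ribbon category equivalent to the tilting modules of Lusztig's quantum group. We deduce that the ordinary modules of the simple quotient $L_k(\mathfrak g)$ form the semisimplification of the tilting category. This determines the simple ordinary modules, their fusion rules and their braiding, including at all non-admissible levels. For $\mathfrak{sl}_n$ we give the simple modules and fusion rules in closed form.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with lacing number $r$, and normalize long roots to have squared length 2. For $\lambda$ in the set $\Lambda^+$ of dominant integral weights, let $E_\lambda$ be the simple module, $\lambda^*=-w_0\lambda$ and $c_\lambda=(\lambda,\lambda+2\rho)$. Throughout,
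$$\kappa=k+h^\vee\in\mathbb Q_{>0},\qquad \zeta^x=e^{\pi i x/(r\kappa)}\quad(x\in\mathbb Q).$$

A *module* over $V^k=V^k(\mathfrak g)$ or $L_k(\mathfrak g)$ means a grading-restricted generalized module. Let $L_k(\lambda)$ be the simple quotient of the Weyl module $V^k(\lambda)$. Let $\mathcal P^k$ be the category of finitely generated projective $V^k$-modules, and $KL_k$ the category of finitely generated $L_k(\mathfrak g)$-modules.

Tensor structures are the standard ones of [HLZ]. The fusion product $\boxtimes$ is universal for logarithmic intertwining operators, associativity identifies products with iterates, the braiding comes from skew-symmetry, and the twist is $e^{2\pi iL_0}$. Their existence on our categories is part of what we prove.

Let $\mathrm{Tilt}_\zeta$ be the category of tilting modules for Lusztig's quantum group $U_\zeta(\mathfrak g)$, with indecomposable objects $T(\lambda)$. A morphism $g$ is *negligible* if the quantum trace of $gg'$ vanishes for all $g'$. The quotient $\overline{\mathrm{Tilt}}_\zeta$ by these morphisms is semisimple. Its simple objects are the $T(\lambda)$ of nonzero quantum dimension [EO].

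**Theorem A.** *The category $\mathcal P^k$ is closed under fusion and is a ribbon category; in particular, it is rigid. Each $L_k(\lambda)$ has a projective cover $P(\lambda)\in\mathcal P^k$. There is a ribbon equivalence*
$$\mathcal P^k\simeq \mathrm{Tilt}_\zeta,\qquad P(\lambda)\mapsto T(\lambda).$$

**Theorem B.**

1. *Every $L_k(\mathfrak g)$-module is a direct sum of simple modules.*
2. *$L_k(\lambda)$ is an $L_k(\mathfrak g)$-module if and only if $T(\lambda)$ has nonzero quantum dimension.*
3. *There is a ribbon equivalence $KL_k\simeq\overline{\mathrm{Tilt}}_\zeta$ with $L_k(\lambda)\mapsto T(\lambda)$. In particular, for weights as in (2), the multiplicity of $L_k(\nu)$ in $L_k(\lambda)\boxtimes L_k(\mu)$ equals that of $T(\nu)$ in $T(\lambda)\otimes T(\mu)$.*

For $\mathfrak g=\mathfrak{sl}_n$, let $p$ be the numerator of $\kappa$ and write $n=ap+b$ with $0\le b<p$. Consider pairs $(\nu,\mu)$ of partitions such that $\mu$ has at most $a$ parts, $\nu$ has at most $b$ parts, and $\nu_1-\nu_b\le p-b$. If $b=0$, then $\nu$ is empty. Let $[\nu,\mu]$ be the partition consisting of the parts of $\nu$ together with $p$ copies of each part of $\mu$.

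**Theorem C.** *For a partition $\lambda$ with at most $n$ parts, $L_k(\lambda)$ is an $L_k(\mathfrak{sl}_n)$-module if and only if $\lambda=[\nu,\mu]$ for such a pair. Moreover,*
$$L_k([\nu,\mu])\boxtimes L_k([\nu',\mu'])\cong\bigoplus_{(\nu'',\mu'')} N_{\nu\nu'}^{\nu''}\,c_{\mu\mu'}^{\mu''}\;L_k([\nu'',\mu'']).$$
*Here $|\nu''|=|\nu|+|\nu'|$, the number $c$ is a Littlewood–Richardson coefficient, and $N$ is the fusion coefficient of $\mathfrak{sl}_b$ at level $p-b$ (equal to 1 if $b\le1$).*

For $L_{-5/2}(\mathfrak{sl}_4)$ we have $p=3$ and $a=b=1$. The partition $[(x),(y)]$ gives the module $\pi_{x-y}$ of Adamović, Perše and Vukorepa [APV], and we recover their rule $\pi_i\boxtimes\pi_j=\pi_{i+j}$. Theorem C depends only on $p$. This explains their observation that levels $-5/2$ and $-1$ have the same fusion rules.

### Previous results and what is new

- **Negative and integrable levels.** Kazhdan and Lusztig [KL] related affine Lie algebras to quantum groups for $\kappa\notin\mathbb Q_{\ge0}$, with some restrictions. Finkelberg [Fi] deduced Theorem B(3) for positive integers $k$, with a few exceptions.
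- **Admissible levels.** Arakawa [Ar] proved semisimplicity and classified the simple modules. Creutzig, Huang and Yang [CHY] constructed the tensor structure and conjectured the equivalence. Liu and Wang [LW] recently proved it in types ADE. In the other types they deduce it from a forthcoming paper on negative levels.
- **Non-admissible levels.** Special families were treated in [AKMPP, CY, APV, ACPV], among others. The preprint [R] announces that $KL_k$ is semisimple and ribbon for all $\kappa\in\mathbb Q_{>0}$, deferring the proof to a later paper. We claim no priority for those two properties.
- **The universal algebra.** McRae and Yang [MY] proved the tensor equivalence of Theorem A for $\mathfrak{sl}_2$ and asked whether it holds in higher rank. An additive equivalence follows from Soergel's duality [So] wherever [KL] applies. Coulembier [Co] used it to compare tensor ideals with submodules of $V^k$.

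To our knowledge, Theorem A is new in higher rank, and Theorem B(2)–(3) is new at general non-admissible levels. There is no restriction on the type or on the order of $\zeta$. Our proof uses the Kazhdan–Lusztig equivalence only at irrational level.

### Method

We deform the level and recover weight spaces from invariants in products with two large Weyl modules. Both ideas come from [KL, Part IV]. There are two new ingredients.

First, one matrix coefficient of the Drinfeld associator is nonzero for every $\kappa>0$, because the Knizhnik–Zamolodchikov (KZ) equation preserves a cone of positive semidefinite operators (§4). This yields a monoidal functor to lattices without assuming rigidity (§5). Second, an argument with extremal weights forces these lattices to be stable under Lusztig's divided powers (§6). Rigidity then follows (§7).

## 2. Results that we quote

Let $R$ be the ring of germs at $\kappa$ of holomorphic functions of a variable $s$. It is a discrete valuation ring with uniformizer $\hbar=s-\kappa$. Let $K$ be its fraction field and $\mathbb K$ an algebraic closure of $K$. Put $q^x=e^{\pi ix/(rs)}\in R^\times$.

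A bar over a module denotes reduction modulo $\hbar$, and $\doteq$ denotes equality up to a factor in $R^\times$. An *$R$-form* of a finite-dimensional $\mathbb K$-space is the $R$-span of a basis.

### 2.1. Quantum groups

Let $U_R$ be Lusztig's form of $U_q(\mathfrak g)$ over $R$, with divided powers $e_i^{(n)},f_i^{(n)}$. A *$U_R$-lattice* is a type 1 weight module that is free of finite rank over $R$. *Weyl* and *good* filtrations have as quotients Weyl modules $\Delta(\lambda)$ and dual Weyl modules $\nabla(\lambda)$, respectively. A module with both is tilting. We call $\lambda$ *large* if all $\langle\lambda,\alpha_i^\vee\rangle$ are sufficiently large.

**(Q1)** Tensor products preserve good filtrations. A good filtration can be arranged so that highest weights increase from bottom to top, in any total order refining dominance. If $X$ has a Weyl filtration and $Y$ a good filtration, then $\mathrm{Hom}(X,Y)/\hbar=\mathrm{Hom}(\bar X,\bar Y)$. See [Lu, Ch. 27], [Ka] and [AP].

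**(Q2)** Every weight vector of a $U_R$-lattice lies in the image of a homomorphism from some $\Delta(\lambda)\otimes\Delta(\mu)$. Over $\mathbb K$, for finite-dimensional $X$ and large $\lambda$, the invariants of $\Delta((\lambda+\nu)^*)\otimes X\otimes\Delta(\lambda)$ map bijectively to $X_\nu$. The map takes the lowest weight coefficient in the first factor and the highest in the last. See [Lu, 23.3, 31.2].

**(Q3)** Lusztig's symmetries $T_w$ map $X_\nu$ bijectively to $X_{w\nu}$ for every $U_R$-lattice $X$, and commute with homomorphisms [Lu, 5.2].

**(Q4)** Some nontrivial Weyl module of $U_\zeta$ is simple. If $\zeta^2=1$, all are simple [Lu, 33.2]. Otherwise take the Steinberg weight $\sum(\ell_i-1)\omega_i$, where $\ell_i$ is the order of $\zeta^{r(\alpha_i,\alpha_i)}$ [An, Ne].

### 2.2. Generic level

Consider $\hat{\mathfrak g}$-modules over $K$ of level $s-h^\vee$. Put $\mathfrak n=\mathfrak g\otimes t^{-1}\mathbb C[t^{-1}]$ and $\Omega=\sum x_\alpha\otimes x_\alpha$, where $(x_\alpha)$ is an orthonormal basis of $\mathfrak g$. We recall the standard theory [EFK, KL].

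Weyl modules over $K$ are simple, and induction $E\mapsto \mathrm{Ind}\,E$ from finite-dimensional $\mathfrak g$-modules is fully faithful. There is a unique intertwining operator $\mathcal Y$ from $\mathrm{Ind}\,E\otimes\mathrm{Ind}\,E'$ to $\mathrm{Ind}(E\otimes E')$ with
$$\mathcal Y(v,z)v'\equiv z^{\Omega/s}(v\otimes v')\pmod{\mathfrak n}\qquad(v\in E,\ v'\in E').$$

On top spaces, the product $\mathcal Y(\cdot,1)\mathcal Y(\cdot,z)$ and the iterate $\mathcal Y(\mathcal Y(\cdot,1-z)\cdot,z)$ are the solutions
$$\Psi_0=z^{\Omega_{23}/s}(1+O(z)),\qquad \Psi_1=(1-z)^{\Omega_{12}/s}(1+O(1-z))$$
of the KZ equation
$$s\Psi'=\Psi\Big(\frac{\Omega_{23}}z+\frac{\Omega_{12}}{z-1}\Big).\tag{1}$$
The Drinfeld associator is $\Phi=\Psi_0\Psi_1^{-1}$. It is meromorphic in $s\in\mathbb C^\times$. For $z_1>z_2>z_1-z_2>0$,
$$\mathcal Y(v_1,z_1)\mathcal Y(v_2,z_2)v_3=\Phi\,\mathcal Y(\mathcal Y(v_1,z_1-z_2)v_2,z_2)v_3.\tag{2}$$

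We need a uniformity property of (2). In a small disc around $\kappa$, the recursions for the power series in $\Psi_0$ and $\Psi_1$ are singular at only finitely many steps, and only at $s=\kappa$. After multiplication by a fixed power of $\hbar$, these series therefore have holomorphic coefficients and converge locally uniformly in $(s,z)$. The same holds for any matrix coefficient of either side of (2). Indeed, homogeneity and the Ward identities express it as a finite combination of entries of $\Psi_0(z_2/z_1)$ or $\Psi_1(z_2/z_1)$.

The *Drinfeld category* consists of finite-dimensional $\mathfrak g$-modules, with associator $\Phi$ and braiding $\mathrm{flip}\circ e^{\pi i\Omega/s}$.

**(D)** For each complex number $s\notin\mathbb Q$, this category is braided equivalent to the category of finite-dimensional type 1 $U_q(\mathfrak g)$-modules, preserving highest weights [KL, NT].

(The opposite sign convention in (1) is reconciled by the standard equivalence between $U_q$-modules and $U_{q^{-1}}$-modules with reversed braiding.)

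Statement (D) also holds over $\mathbb K$. In rational bases, the entries of all associators and the functions $q^x$ generate a countable field $K_0$ of meromorphic functions. Evaluation at a point outside a countable set embeds $K_0$ in $\mathbb C$. This embedding extends to a field isomorphism $\mathbb K\cong\mathbb C$, since both fields are algebraically closed of cardinality continuum. Transport (D) along this isomorphism.

## 3. Fusion over $R$

### 3.1. The category $\mathcal C$

Let $\mathcal M$ be the category of $\mathfrak g$-locally finite $\hat{\mathfrak g}$-modules over $R$, of level $s-h^\vee$, with a grading $M=\bigoplus_{h\in\mathbb Q_{\ge0}}M_{[h]}$ such that:

- each $M_{[h]}$ is finitely generated over $R$;
- $x(n)M_{[h]}\subset M_{[h-n]}$ for $x\in\mathfrak g$;
- $L_0-h$ is nilpotent on $M_{[h]}/\hbar M_{[h]}$.

On $M_{[h]}$, the operator $L_0$ satisfies a monic polynomial congruent to a power of $X-h$. These polynomials are pairwise comaximal. Hence maps commuting with $L_0$ preserve degrees, and $L_0$-stable $R$-submodules are graded. The objects killed by $\hbar$ are exactly the $V^k$-modules, because lowest conformal weights have the form $c_\lambda/2\kappa\ge0$.

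Let $\mathcal C\subset\mathcal M$ be the full subcategory of modules that are free over $R\otimes U(\mathfrak n)$ on a finite homogeneous basis. It contains $V_\lambda=\mathrm{Ind}(R\otimes E_\lambda)$; put $\mathbf 1=V_0$. Finitely generated graded projective modules over $R\otimes U(\mathfrak n)$ are free. Thus $\mathcal C$ is closed under summands and under kernels of surjections. The functor $\tau(M)=M/\mathfrak nM$ is exact on $\mathcal C$ and takes values in free $R$-modules.

Fix a total order $\preceq$ on $\Lambda^+$ along which $c_\lambda$ is nondecreasing. It refines dominance. The lowest graded piece of $M\in\mathcal C$ generates a direct sum of modules $V_\lambda$, and the quotient is again in $\mathcal C$. Iterating gives the *canonical filtration*:
$$M_{\preceq\lambda}/M_{\prec\lambda}\cong V_\lambda\otimes_R M^\lambda,\qquad M^\lambda\text{ free over }R.$$

It splits over $K$, because $(c_\lambda-c_\mu)/2s$ is an integer only when $c_\lambda=c_\mu$. Hence $M_K=\mathrm{Ind}\,\tau(M)_K$, and $\mathrm{Hom}(M,N)$ is a full $R$-lattice in $\mathrm{Hom}_{\mathfrak g}(\tau(M)_K,\tau(N)_K)$.

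Positive modes kill $M_{[0]}$, and $\mathfrak g$ acts trivially on it since $c_\lambda>0$ for $\lambda\neq0$. So
$$H(M):=\mathrm{Hom}(\mathbf 1,M)=M_{[0]}$$
is an exact functor.

### 3.2. The product

For $M,N\in\mathcal C$ put $W=\mathrm{Ind}(\tau(M)_K\otimes\tau(N)_K)$. Grade $W$ by the values at $s=\kappa$ of the eigenvalues of $L_0$. Define $M\boxtimes N\subset W$ as the $R$-span of the homogeneous components of all $\mathcal Y(v,1)v'$ with $v\in M$, $v'\in N$.

For $x\in\mathfrak g$ and $f\in\mathbb C[t^{\pm1},(t-1)^{-1}]$, we have the Ward identity
$$(xf)_\infty\mathcal Y(v,1)v'=\mathcal Y((xf)_1v,1)v'+\mathcal Y(v,1)(xf)_0v'.\tag{3}$$
Subscripts denote Laurent expansions at the indicated points. Let $\mathfrak a$ be the Lie algebra spanned by the $xf$ with $f(\infty)=0$. It acts on $M\otimes_RN$ through the expansions at $1$ and $0$.

**Proposition 3.1.** *The module $M\boxtimes N$ lies in $\mathcal C$, spans $W$ over $K$, and is exact in each variable. We have*
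$$\tau(M\boxtimes N)=(M\otimes N)/\mathfrak a(M\otimes N),\qquad \tau(V_\lambda\boxtimes V_\mu)=R\otimes E_\lambda\otimes E_\mu.$$
*Its reduction modulo $\hbar$ is the fusion product of $\bar M$ and $\bar N$.*

*Proof.* Stability under $\hat{\mathfrak g}$ follows from (3) with $f=t^n$.

Filter $M\otimes N$ by total degree. For $n>0$, the elements $x(t-1)^{-n}$ and $xt^{-n}$ act with leading terms $x(-n)\otimes1$ and $1\otimes x(-n)$. By PBW, $M\otimes N$ is free over $R\otimes U(\mathfrak a)$, on the products of basis vectors of $M$ and $N$.

Since $\mathfrak g$ is perfect, the $j$th term of the lower central series of $\mathfrak a$ consists of the elements vanishing to order at least $j$ at infinity. Expansion at infinity therefore gives
$$U(\mathfrak a)/\mathfrak a^jU(\mathfrak a)\cong U(\mathfrak n)/\mathfrak n^jU(\mathfrak n)=:U_j.$$
By (3), $\mathcal Y(\cdot,1)$ induces a $U_j$-linear map
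$$Q_j:=(M\otimes N)/\mathfrak a^j(M\otimes N)\longrightarrow W/\mathfrak n^jW.$$
Over $K$, both sides are free over $K\otimes U_j$ of the same rank. The map over $K$ is surjective for $j=1$, hence bijective for all $j$ by Nakayama's lemma.

So $Q_j$ embeds as a full lattice. It is $L_0$-stable, because
$$L_0\mathcal Y(v,1)v'=\mathcal Y((L_0+L_{-1})v,1)v'+\mathcal Y(v,1)L_0v'.$$
It is therefore graded, and equals the image of $M\boxtimes N$. Since $\mathfrak n^jW$ lies in degrees at least $j$,
$$(M\boxtimes N)_{[h]}=(Q_j)_{[h]}\qquad(j>h).\tag{4}$$

Homogeneous lifts of a homogeneous basis of $Q_1$ form an $R\otimes U_j$-basis of every $Q_j$. By (4) they form an $R\otimes U(\mathfrak n)$-basis of $M\boxtimes N$. This proves membership in $\mathcal C$ and the formulas for $\tau$. Freeness over $R\otimes U(\mathfrak a)$ makes $Q_j$ exact in each variable, so (4) gives exactness of $\boxtimes$.

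Finally, let $\mathcal Z$ be a logarithmic intertwining operator from $\bar M\otimes\bar N$ to a $V^k$-module. By (3), the degree $h$ component of $\mathcal Z(\cdot,1)$ factors through $\bar Q_j$ for $j>h$. It commutes with $L_0$, so it factors through $(\bar Q_j)_{[h]}$. By (4), $\mathcal Z(\cdot,1)$ factors uniquely through a graded map on $\overline{M\boxtimes N}$. This map is a homomorphism by (3), which is the required universal property. ∎

The operators $z^{L_0}$ preserve every object of $\mathcal C$, since exponentials of holomorphic matrices are holomorphic. So we may use $\mathcal Y(\cdot,z)$ in place of $\mathcal Y(\cdot,1)$ in the definition of $\boxtimes$, for any $z\neq0$ with a choice of logarithm.

**Proposition 3.2.** *The constraints of the Drinfeld category make $(\mathcal C,\boxtimes)$ a braided monoidal category. Their reductions are the standard constraints for fusion.*

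*Proof.* For $M=\mathbf 1$, the operator $\mathcal Y$ is the module vertex operator, so $\mathbf 1\boxtimes N=N$. The braiding sends $\mathcal Y(v,1)v'$ to $e^{L_{-1}}\mathcal Y(v',e^{\pi i})v$. Hence it preserves the lattices, and so does its inverse.

For associativity, fix $M_1,M_2,M_3$ and a $K$-linear functional $\phi$ on one graded piece of their triple product over $K$. For homogeneous $v_i\in M_i$, let $g(s,z_1,z_2)$ be the result of applying $\phi$ to (2). Then $g=\sum_hg_h$, where
$$g_h=\phi\big(\mathcal Y(v_1,z_1)\,(\mathcal Y(v_2,z_2)v_3)_{[h]}\big).$$

By the uniform convergence in §2.2, Laurent coefficients in $\hbar$ can be taken term by term. A fixed Laurent coefficient of $g_h$ is $z_1^{d_1-h}z_2^{d_2+h}$ times a polynomial in $\log z_1,\log z_2$. Here $d_1,d_2$ and a bound on the degree of the polynomial are independent of $h$. Convergent expansions of this form are unique. So $g$ is regular at $s=\kappa$ for all $z_1,z_2$ if and only if every $g_h$ is.

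Consequently, $\phi$ is $R$-valued on $M_1\boxtimes(M_2\boxtimes M_3)$ exactly when all the functions $g$ are regular. Apply the same argument to the right side of (2), with variables $z_2$ and $z_1-z_2$. It shows that this condition holds exactly when $\phi$ is $R$-valued on $\Phi((M_1\boxtimes M_2)\boxtimes M_3)$. The two lattices have the same dual in each degree, so they are equal.

The coherence axioms hold because they hold over $K$. Setting $s=\kappa$ in (2), term by term, gives the identity that defines the standard associativity isomorphism. ∎

### 3.3. Projective objects

**Lemma 3.3.** *Let $E$ be a finite-dimensional $\mathfrak g$-module and $h\in\mathbb Q_{\ge0}$. The exact functor $N\mapsto\mathrm{Hom}_{\mathfrak g}(E,N_{[h]})$ on $\mathcal M$ is represented by an object $P_{E,h}\in\mathcal C$. For $N\in\mathcal C$ there is a natural isomorphism*
$$\mathrm{Hom}(P_{E,h},N)\cong H(P_{E^*,h}\boxtimes N).\tag{5}$$

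*Proof.* Let $B$ be the quotient of $U(\mathfrak g[t])\otimes_{U(\mathfrak g)}E$ by its part of $t$-degree greater than $h$. The module $I$ induced from $R\otimes B$ has a finite filtration by modules $V_\lambda$. Decomposing it under $L_0$ as in §3.1 shows that $I\in\mathcal C$.

We have $\mathrm{Hom}(I,N)=\mathrm{Hom}_{\mathfrak g}(E,N^{(h)})$, where $N^{(h)}$ is the subspace killed by $U(t\mathfrak g[t])_{>h}$. This subspace is graded and contains $N_{[h]}$. Projection onto $N_{[h]}$ defines an idempotent of $I$ by Yoneda's lemma. Its image is $P_{E,h}$.

By Proposition 3.1, $H(M\boxtimes N)$ is the module of coinvariants of $M\otimes N$ under $\mathfrak g\oplus\mathfrak a=\mathfrak g[u^{\pm1}]$, where $u=t/(1-t)$. The local coordinates $u$ at $0$ and $u^{-1}$ at $1$ differ from $t$ and $t-1$ by Möbius transformations. These changes are implemented by the natural invertible operators $e^{\pm L_1}$ and $e^{\pi iL_0}$.

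Thus the $R$-dual $H(M\boxtimes N)^*$ is the module of pairings satisfying $\langle x(n)v,v'\rangle=-\langle v,x(-n)v'\rangle$. For such a pairing $L_0$ is self-adjoint, by the Sugawara formula. So this module is $\mathrm{Hom}(M,N')$, where $N'=\bigoplus_h N_{[h]}^*\in\mathcal M$ is the contragredient. For $M=P_{E^*,h}$ it equals $\mathrm{Hom}_{\mathfrak g}(E,N_{[h]})^*$. Dualizing these free $R$-modules gives (5). ∎

Every finitely generated object of $\mathcal M$ is a quotient of a finite sum of modules $P_{E,h}$.

## 4. Positivity

We now write $XY$ for $X\boxtimes Y$ and suppress associators. The top quotient and bottom submodule of the canonical filtrations give maps
$$\mathsf m:V_\lambda V_\mu\twoheadrightarrow V_{\lambda+\mu},\qquad \mathsf j:V_\mu\hookrightarrow V_{\lambda^*}V_{\lambda+\mu}.$$
For the second, note that $E_\mu$ occurs once in $E_{\lambda^*}\otimes E_{\lambda+\mu}$, and all other constituents have larger highest weight. Both maps are determined up to $R^\times$. Let $\mathsf i_\lambda:\mathbf 1\to V_{\lambda^*}V_\lambda$ be the case $\mu=0$ of $\mathsf j$.

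**Proposition 4.1.** *We have $(1\boxtimes\mathsf m)(\mathsf i_\lambda\boxtimes1)\doteq\mathsf j$.*

*Proof.* Give $E_\lambda$ and $E_\mu$ Hermitian forms invariant under a compact form of $\mathfrak g$, and choose the $x_\alpha$ to act by Hermitian operators. Put $\mathcal A=\mathrm{End}_{\mathfrak g}(E_\lambda\otimes E_\mu)$. Let $\Pi\in\mathcal A$ be the orthogonal projection onto $E_{\lambda+\mu}$, and let $\iota:\mathbb C\to E_\lambda^*\otimes E_\lambda$ be the coevaluation.

By Proposition 3.1 and exactness of $\tau$, the maps $\mathsf m,\mathsf i_\lambda,\mathsf j$ act on top spaces as unit multiples of $\Pi$, $\iota$ and $(1\otimes\Pi)(\iota\otimes1)$. Hence
$$(1\otimes\Pi)\,\Phi\,(\iota\otimes1)=g(s)\,(1\otimes\Pi)(\iota\otimes1)$$
for some $g\in R$. We must show that $g(\kappa)\ne0$.

For $A\in\mathcal A$ put
$$\tilde A=(\mathrm{ev}\otimes1)(1\otimes A):E_\lambda^*\otimes E_\lambda\otimes E_\mu\to E_\mu,\qquad \Theta(A)=\sum_\alpha(x_\alpha\otimes1)A(x_\alpha\otimes1).$$
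Every $\mathfrak g$-map between these spaces has the form $\tilde A$, and
$$\tilde A\,\Omega_{23}=\widetilde{A\Omega},\qquad \tilde A\,\Omega_{12}=-\widetilde{\Theta(A)},\qquad \mathrm{tr}\big(\tilde A(\iota\otimes1)\big)=\mathrm{tr}A.$$
The map $\Theta$ preserves positive semidefinite operators.

Write $\tilde\Pi\,\Psi_0(z)=z^{(\lambda,\mu)/s}\sum_{n\ge0}\tilde A_nz^n$. Equation (1) becomes
$$A_0=\Pi,\qquad A_n\big(sn+(\lambda,\mu)-\Omega\big)=\sum_{j<n}\Theta(A_j).$$
The operator $\Omega$ is Hermitian and central in $\mathcal A$, with largest eigenvalue $(\lambda,\mu)$. Since $\kappa>0$, the factor in parentheses is positive definite at $s=\kappa$ for $n\ge1$. By induction, every $A_n$ is regular at $\kappa$ and positive semidefinite there. So $A(z)=\sum A_n(\kappa)z^n$ satisfies
$$0<\|A(z)\|\le\mathrm{tr}A(z)\qquad(0<z<1).$$

Similarly, write $\Psi_1(z)^{-1}(\iota\otimes1)=(1-z)^{c_\lambda/s}\sum_{n\ge0}\chi_n(1-z)^n$. Then
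$$\chi_0=\iota\otimes1,\qquad (sn+c_\lambda+\Omega_{12})\chi_n=\Omega_{23}\sum_{j<n}\chi_j.$$
Since $\Omega_{12}\ge-c_\lambda$, this series is also regular at $\kappa$.

Compose the two series, set $s=\kappa$, and take the trace on $E_\mu$. As $z\to1^-$,
$$g(\kappa)\,\mathrm{tr}\,\Pi=z^{(\lambda,\mu)/\kappa}(1-z)^{c_\lambda/\kappa}\Big(\mathrm{tr}A(z)+O\big((1-z)\|A(z)\|\big)\Big).$$
The right side is nonzero for $z$ close to 1. ∎

**Corollary 4.2.** *We have $(\mathsf m\boxtimes\mathsf m)(1\boxtimes\mathsf i_\lambda\boxtimes1)\,\mathsf i_\mu\doteq\mathsf i_{\lambda+\mu}$.*

*Proof.* By Proposition 4.1, the left side is, up to a unit, the image of $\mathsf i_\mu$ under
$$H(V_{\mu^*}V_\mu)\xrightarrow{1\boxtimes\mathsf j}H(V_{\mu^*}V_{\lambda^*}V_{\lambda+\mu})\xrightarrow{\mathsf m\boxtimes1}H(V_{(\lambda+\mu)^*}V_{\lambda+\mu}).$$
All three modules are free of rank one. By exactness, the first map is injective with free cokernel and the second is surjective. Both are therefore isomorphisms. ∎

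## 5. A monoidal functor to lattices

By (D) over $\mathbb K$, there is a faithful braided monoidal functor $X\mapsto\underline X$ from $\mathcal C$ to $U_q(\mathfrak g)$-modules over $\mathbb K$. We identify $\underline{XY}=\underline X\otimes\underline Y$. Then $\mathrm{Hom}(X,Y)$ is an $R$-form of $\mathrm{Hom}(\underline X,\underline Y)$. In particular, $H(X)$ is an $R$-form of the invariants of $\underline X$.

We choose functionals $\xi_\lambda$ on $\underline V_\lambda$, supported in weight $\lambda$, and $\eta_\lambda$ on $\underline V_{\lambda^*}$, supported in weight $-\lambda$, such that
$$\xi_{\lambda+\mu}\mathsf m\doteq\xi_\lambda\otimes\xi_\mu,\qquad \eta_{\lambda+\mu}\mathsf m\doteq\eta_\lambda\otimes\eta_\mu,\qquad(\eta_\lambda\otimes\xi_\lambda)\mathsf i_\lambda\doteq1.\tag{6}$$
To do so, put $\xi_0=\eta_0=1$ and arrange the third identity for fundamental weights. Define the remaining functionals through the top quotients of products of fundamental Weyl modules. The order of the factors matters only up to a unit, since the braiding acts on highest and lowest weight lines by the flip times a power of $q$. This gives the first two identities. The third follows by induction from Corollary 4.2.

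Define $F^\lambda(X)=\bigoplus_\nu F^\lambda(X)_\nu$ by
$$F^\lambda(X)_\nu=(\eta_{\lambda+\nu}\otimes1\otimes\xi_\lambda)\,H(V_{(\lambda+\nu)^*}XV_\lambda)\subset\underline X_\nu,\tag{7}$$
with value zero when $\lambda+\nu$ is not dominant. This is functorial in $X$. By (Q2), for large $\lambda$ the map in (7) is injective and $F^\lambda(X)$ is an $R$-form of $\underline X$. By (6), $F^\lambda(\mathbf 1)=R$.

**Proposition 5.1.** *For large $\lambda$, the form $F(X)=F^\lambda(X)$ is independent of $\lambda$. The functor $F$ is exact, and $F(XY)=F(X)\otimes_RF(Y)$ inside $\underline X\otimes\underline Y$.*

*Proof.* **Step 1: one inclusion.** We show that
$$F^\lambda(X)\otimes F^{\lambda'}(Y)\subset F^{\lambda+\lambda'}(XY).\tag{8}$$
Take invariants in $V_{\mu^*}XV_\lambda$ and $V_{\mu'^*}YV_{\lambda'}$ and form their product. Braid $V_\lambda$ to the right past $V_{\mu'^*}Y$. Then braid $V_{\mu'^*}$ to the left past $X$, and apply $\mathsf m$ at both ends.

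At each move we may use either the braiding or the reverse braiding. For the first move, choose the one whose quasi-$R$-matrix acts on $\underline V_\lambda$ by lowering operators. For the second, choose the one acting on $\underline V_{\mu'^*}$ by raising operators. Since $\xi f_i=0$ and $\eta e_i=0$, only a power of $q$ survives when we apply the functionals. Now (6) gives (8).

**Step 2: stabilization.** Taking $Y=\mathbf 1$ shows that the $F^\lambda(X)$ form a directed family. Let $F(X)$ be their union. Choose $X'\in\mathcal C$ with $\underline{X'}\cong\underline X^*$. Since $R$-forms are Zariski dense, some morphism $X'X\to\mathbf 1$ induces a perfect pairing of $\underline{X'}$ with $\underline X$.

By (8), this pairing sends $F(X')\otimes F(X)$ into $F(\mathbf 1)=R$. So $F(X)$ lies in the dual of an $R$-form of $\underline{X'}$. As $R$ is Noetherian, the family stabilizes. Exactness of $F$ follows from that of $H$ and $\boxtimes$.

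**Step 3: the reverse inclusion.** Take $\lambda$ large and put $Z=YV_\lambda$. Its Weyl constituents have highest weights $\lambda+\nu$, where $\nu$ is a weight of $\underline Y$. Order these $\nu$ by applying $\preceq$ to $\lambda+\nu$.

Let $\mathrm{pr}_\nu:\underline Z\to\underline Y_\nu$ be $1\otimes\xi_\lambda$ followed by projection. It is supported in weight $\lambda+\nu$, so it vanishes on $\underline{Z_{\prec\lambda+\nu}}$. On the subquotient $\underline V_{\lambda+\nu}\otimes Z^{\lambda+\nu}$ it has the form $\xi_{\lambda+\nu}\otimes\psi_\nu$. Exactness gives
$$H(V_{(\lambda+\nu)^*}Z)=H(V_{(\lambda+\nu)^*}Z_{\preceq\lambda+\nu})\cong\mathsf i_{\lambda+\nu}\otimes Z^{\lambda+\nu}.$$
By (6) and (7), $\psi_\nu$ therefore maps $Z^{\lambda+\nu}$ isomorphically onto $F(Y)_\nu$.

Let $0\ne y\in F(XY)_\gamma$. It comes from an element $u\in H(AZ)$, where $A=V_{(\lambda+\gamma)^*}X$. Let $\nu$ be minimal with $u\in H(AZ_{\preceq\lambda+\nu})$. The components of $y$ in $\underline X\otimes\underline Y_{\nu'}$ vanish for $\nu'$ above $\nu$. Its $\nu$-component is obtained by applying
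$$(\eta_{\lambda+\gamma}\otimes1\otimes\xi_{\lambda+\nu})\otimes\psi_\nu$$
to the nonzero image of $u$ in $H(AV_{\lambda+\nu})\otimes Z^{\lambda+\nu}$. Since $\lambda+\nu$ is large, this is a nonzero element of $F(X)\otimes F(Y)_\nu$.

Thus the top nonzero component of $y$ lies in $F(X)\otimes F(Y)$. By (8) we may subtract it and remain in $F(XY)$. Induction on $\nu$ finishes the proof. ∎

By exactness,
$$F(X_{\preceq\lambda})=F(X)\cap\underline{X_{\preceq\lambda}}.\tag{9}$$
For $\lambda=0$, this says that $H(X)$ is the module of invariant vectors in $F(X)$.

Put $G_\lambda=F(V_\lambda)$. Then $\mathsf m(G_\lambda\otimes G_\mu)=G_{\lambda+\mu}$. Also
$$\xi_\lambda(G_\lambda)=R=\eta_\lambda(G_{\lambda^*}).$$
To see this, combine two adjacent functionals in (7) using (6), and use that $H$ preserves the surjection induced by $\mathsf m$.

## 6. The action of the quantum group

Rescaling $e_i$ and $f_i$ by mutually inverse elements of $\mathbb K^\times$ preserves the Hopf structure and the $R$-matrix. We rescale so that
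$$f_i\,(G_{\omega_i})_{\omega_i}=(G_{\omega_i})_{\omega_i-\alpha_i},\tag{10}$$
and define $U_R$ using these generators. Let $\nabla_\lambda\subset\underline V_\lambda$ be the dual Weyl lattice with the same highest weight line as $G_\lambda$. It is the largest graded $U_R$-submodule on which $\xi_\lambda$ is $R$-valued.

**Lemma 6.1.** *The forms $G_\lambda$ and $\nabla_\lambda$ agree in every extremal weight $w\lambda$.*

*Proof.* Write $(G_\lambda)_{w\lambda}=\phi_w(\lambda)(\nabla_\lambda)_{w\lambda}$, with $\phi_w(\lambda)\in\mathbb K^\times/R^\times$. The map $\mathsf m:\nabla_\lambda\otimes\nabla_\mu\to\nabla_{\lambda+\mu}$ is bijective in weight $\lambda+\mu$, hence in weight $w(\lambda+\mu)$ by (Q3). So $\phi_w$ extends to a homomorphism on the weight lattice. We have $\phi_1=1$, and $\phi_{s_i}(\omega_i)=1$ by (10).

Put $\omega=\omega_i$ and $\beta=\omega+s_i\omega=2\omega-\alpha_i$. The top quotient of $Z=\ker(\mathsf m:V_\omega V_\omega\to V_{2\omega})$ is a surjection $\pi:Z\to V_\beta$. Exactness of $F$ gives
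$$G_\beta=\pi\big(\underline Z\cap(G_\omega\otimes G_\omega)\big).$$
Compare this with the $U_R$-lattice $B=\pi(\underline Z\cap(\nabla_\omega\otimes\nabla_\omega))$. The $w\beta$ weight space of $\underline V_\omega\otimes\underline V_\omega$ is the sum of the two products of the lines of weights $w\omega$ and $ws_i\omega$. Hence
$$(G_\beta)_{w\beta}=\phi_w(\omega)\,\phi_{ws_i}(\omega)\,B_{w\beta}.$$

For $w=1$ this gives $B_\beta=(\nabla_\beta)_\beta$. By (Q3), $B_{w\beta}=(\nabla_\beta)_{w\beta}$ for every $w$. Therefore $\phi_w(\beta)=\phi_w(\omega)\phi_{ws_i}(\omega)$, that is,
$$\phi_{ws_i}(\omega_i)=\phi_w(s_i\omega_i).$$
The same identity holds with $\omega_j$ in place of $\omega_i$ for $j\ne i$, since $s_i\omega_j=\omega_j$. So $\phi_{ws_i}=\phi_w\circ s_i$, and induction on length gives $\phi_w=1$. ∎

**Lemma 6.2.** *Every $F(X)$ is stable under $U_R$.*

*Proof.* The functionals $\xi_\lambda e_i^{(n)}$ and $\eta_\lambda f_i^{(n)}$ are $R$-valued on $G_\lambda$ and $G_{\lambda^*}$, respectively. For fundamental $\lambda$, each is zero or supported in an extremal weight, so Lemma 6.1 applies. The general case follows from (6), the coproduct formula for divided powers, and the equality $\mathsf m(G_\lambda\otimes G_\mu)=G_{\lambda+\mu}$.

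A weight vector of $F(X)$ has the form $y=(\eta_\mu\otimes1\otimes\xi_\lambda)u$, where $u$ is an invariant vector in $G_{\mu^*}\otimes F(X)\otimes G_\lambda$. For $n\ge1$, apply $\eta_\mu\otimes1\otimes\xi_\lambda$ to the equation $e_i^{(n)}u=0$. Since $\eta_\mu e_i=0$, we get
$$e_i^{(n)}y=-\sum_{j=1}^nq^{d_j}\,e_i^{(n-j)}\big(\eta_\mu\otimes1\otimes\xi_\lambda e_i^{(j)}\big)u$$
for some integers $d_j$. The right side lies in $F(X)$ by induction on $n$. The argument for $f_i^{(n)}$ is the same, using $\xi_\lambda f_i=0$. ∎

**Lemma 6.3.** *We have $G_\lambda\cong\nabla(\lambda)$. Hence every $F(X)$ has a good filtration.*

*Proof.* By Lemma 6.2, $G_\sigma\subset\nabla_\sigma$ for all $\sigma$. If $\bar\nabla_\sigma$ is simple, Nakayama's lemma gives equality. This applies to all minuscule weights and to a nonzero weight from (Q4).

The sum of the corresponding $E_\sigma$ is a faithful representation of the simply connected group. So for any $\lambda$, some product $X$ of these $V_\sigma$ has $X^\lambda\ne0$.

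By (Q1), $F(X)$ has a good filtration ordered by $\preceq$. Its terms are saturated, so by (9) it refines the filtration $F(X_{\preceq\mu})$. Thus $G_\lambda\otimes X^\lambda$ is a sum of copies of $\nabla(\lambda)$. The dual of $G_\lambda$ is then generated by its highest weight line, so it is a Weyl lattice. ∎

## 7. Proof of Theorem A

We have constructed a faithful, exact, braided monoidal functor $F$ from $\mathcal C$ to $U_R$-lattices with good filtrations. It preserves twists, since both twists act on the generic isotypic component of highest weight $\lambda$ by $e^{\pi ic_\lambda/s}$.

**Projectives go to tilting modules.** Let $P=P_{E,h}$ and $P^\vee=P_{E^*,h}$. Let $D$ be the dual lattice of $F(P^\vee)$, taken on the side for which the invariants of $F(P^\vee)\otimes Y$ equal $\mathrm{Hom}(D,Y)$. By (5) and (9), there are natural isomorphisms
$$\mathrm{Hom}(P,N)\cong H(P^\vee N)\cong\mathrm{Hom}_{U_R}(D,F(N))\qquad(N\in\mathcal C).$$
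By Yoneda's lemma, their composite is $f\mapsto F(f)\gamma$ for some $\gamma:D\to F(P)$. Extending scalars shows that $\gamma$ is an isomorphism over $\mathbb K$.

By the dual of (Q2) and Lemma 6.3, every homogeneous functional $D\to R$ factors through a homomorphism $D\to F(V_\lambda V_\mu)$. Every such homomorphism factors through $\gamma$. So $\gamma^*$ is surjective, and $\gamma$ is an isomorphism over $R$.

Thus $F(P)$ is dual to $F(P^\vee)$. It has a Weyl filtration as well as a good one, so it is tilting. Moreover, $F$ is bijective on $\mathrm{Hom}(P,N)$.

**Full faithfulness.** Let $X,N\in\mathcal C$ and $g:F(X)\to F(N)$. Choose a surjection $\pi:Q\to X$ from a finite sum of modules $P_{E,h}$. Then $gF(\pi)=F(f)$ for some $f:Q\to N$. Faithfulness shows that $f$ kills $\ker\pi$. So $f$ descends to $X$, and $F$ sends the resulting map to $g$.

**Rigidity and closure under fusion.** By full faithfulness, evaluation and coevaluation lift to $\mathcal C$. So $P$ is rigid with dual $P^\vee$. Let $\mathcal P_R$ consist of the summands of finite sums of modules $P_{E,h}$. For $Q\in\mathcal P_R$, the functor
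$$\mathrm{Hom}(PQ,-)=\mathrm{Hom}(Q,P^\vee\boxtimes-)$$
is exact on $\mathcal C$. A surjection onto $PQ$ from an object of $\mathcal P_R$ therefore splits. So $\mathcal P_R$ is closed under $\boxtimes$. It contains $\mathbf 1=P_{\mathbb C,0}$.

**Reduction.** For $Q\in\mathcal P_R$ and $N\in\mathcal C$, Lemma 3.3 and (Q1) give
$$\mathrm{Hom}(\bar Q,\bar N)=\mathrm{Hom}(Q,N)/\hbar=\mathrm{Hom}_{U_\zeta}\big(\overline{F(Q)},\overline{F(N)}\big).\tag{11}$$
The modules $\bar P_{E,h}$ are projective generators at level $k$. So $\mathcal P^k$ is the idempotent completion of $\mathcal P_R/\hbar$. By Propositions 3.1 and 3.2, the induced tensor structure is fusion. By (11), we obtain a fully faithful braided monoidal functor $\bar F:\mathcal P^k\to\mathrm{Tilt}_\zeta$ that preserves twists.

Let $P(\lambda)$ be an indecomposable summand of $\bar P_{E_\lambda,c_\lambda/2\kappa}$ mapping onto $L_k(\lambda)$. Its endomorphism ring is finite-dimensional and local, so it is a projective cover.

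The space $\mathrm{Hom}(P(\lambda),V^k(\mu))$ is nonzero for $\mu=\lambda$. It vanishes for $\mu\succ\lambda$, because $V^k(\mu)$ then contains no $E_\lambda$ in degree $c_\lambda/2\kappa$. On the quantum side, the largest $\mu$ with $\mathrm{Hom}(T(\lambda'),\nabla(\mu))\ne0$ is $\lambda'$. By (11), the indecomposable tilting module $\bar F(P(\lambda))$ is $T(\lambda)$. Hence $\bar F$ is an equivalence. ∎

## 8. Proof of Theorem B

Let $J$ be the maximal ideal of $V^k$, which is also its unique maximal submodule. For a submodule $I\subset V^k$ and a module $P$, let $IP$ be the span of the coefficients of $Y(u,z)v$ with $u\in I$, $v\in P$. The next lemma uses the description of tensor ideals by maps to the unit object, as in [Co].

**Lemma 8.1.** *A morphism $g:P'\to P$ in $\mathcal P^k$ is negligible if and only if $g(P')\subset JP$.*

*Proof.* A morphism $f:Q\to V^k$ is negligible exactly when it kills every map $V^k\to Q$. This means $f(Q_{[0]})=0$, or equivalently $f(Q)\subset J$. Also, the image of $f\boxtimes1:Q\boxtimes P\to P$ is $f(Q)P$.

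Suppose $g$ is negligible. Then so is the morphism $f:P'\boxtimes P^*\to V^k$ corresponding to it by rigidity. Since $g$ factors through $f\boxtimes1_P$, its image lies in $JP$.

Conversely, suppose $g(P')\subset JP$. Since $P'$ is finitely generated, there is $f:Q\to V^k$ in $\mathcal P^k$ with $f(Q)\subset J$ and $g(P')\subset f(Q)P$. By projectivity, $g$ factors through the negligible morphism $f\boxtimes1_P$. ∎

Put $S(P)=P/JP$. Projectivity, Lemma 8.1 and Theorem A show that $S$ induces a fully faithful functor $\overline{\mathrm{Tilt}}_\zeta\to KL_k$. So $S(P(\lambda))\ne0$ exactly when $T(\lambda)$ has nonzero quantum dimension. Moreover, every nonzero map $S(P(\mu))\to S(P(\lambda))$ is an isomorphism.

Every $L_k(\mathfrak g)$-module is a sum of images of modules $S(P(\mu))$. Applying this to a submodule of $S(P(\lambda))$ shows that $S(P(\lambda))$ is zero or simple. In the latter case it is $L_k(\lambda)$. Applying it to an arbitrary module proves (1) and (2), and shows that our functor is an equivalence.

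It remains to compare tensor structures. Let $W$ be an $L_k(\mathfrak g)$-module. Intertwining operators from $S(P)\otimes S(P')$ to $W$ correspond to the maps $P\boxtimes P'\to W$ that kill the images of $g\boxtimes1$ and $1\boxtimes g'$ for all negligible $g,g'$. These tensor products are negligible, so their images lie in $J(P\boxtimes P')$. The condition is therefore automatic.

Hence $S(P\boxtimes P')$ is the fusion product of $S(P)$ and $S(P')$. The identities of intertwining operators that define associativity and braiding pass to these quotients, as does the twist. This proves (3). ∎

## 9. Proof of Theorem C

The answer has the same shape as the semisimplification for $GL_n$ in positive characteristic [BEEO]. As in that work, the main tool is Donkin's skew Howe duality.

If $p=1$, every Weyl module is simple and has nonzero quantum dimension, so the theorem follows directly from Theorem B. Assume $p\ge2$. Then $\epsilon=\zeta^2$ has order $p$.

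Let $t^n_\lambda(x_1,\dots,x_n)$ be the characters of the indecomposable polynomial tilting modules of quantum $GL_n$. Let $l_\alpha(y)$ be the characters of the simple polynomial modules in sufficiently many variables. They form a basis of the symmetric functions. Let $s_\beta$ be the Schur functions, and let $\lambda^T$ denote the transposed partition.

We use two results from [Do, §§4.2 and 3.2]. Howe duality gives
$$\prod_{i\le n}\prod_j(1+x_iy_j)=\sum_{\lambda\text{ with }\le n\text{ parts}}t^n_\lambda(x)\,l_{\lambda^T}(y).\tag{12}$$
Steinberg's tensor product theorem gives
$$l_{\alpha+p\beta}(y)=l_\alpha(y)\,s_\beta(y_1^p,y_2^p,\dots)\qquad\text{if all }\alpha_i-\alpha_{i+1}<p.\tag{13}$$

The quantum dimension of $T(\lambda)$ is a nonzero multiple of $t^n_\lambda(1,\epsilon,\dots,\epsilon^{n-1})$. Substitute $x_i=\epsilon^{i-1}$ in (12), and use $\prod_{i=0}^{p-1}(1+\epsilon^iy)=1-(-y)^p$. By the dual Cauchy identity and (12) for $GL_b$, the left side becomes
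$$\Big(\sum_{\mu\text{ with }\le a\text{ parts}}\pm s_\mu(1^a)\,s_{\mu^T}(y^p)\Big)\Big(\sum_{\nu\text{ with }\le b\text{ parts}}t^b_\nu(1,\dots,\epsilon^{b-1})\,l_{\nu^T}(y)\Big).$$

The parts of $\nu^T$ are less than $p$, and $[\nu,\mu]^T=\nu^T+p\mu^T$. So $[\nu,\mu]$ determines $(\nu,\mu)$, and (13) gives
$$l_{\nu^T}(y)\,s_{\mu^T}(y^p)=l_{[\nu,\mu]^T}(y).$$
Comparing coefficients, $T(\lambda)$ has nonzero quantum dimension exactly when $\lambda=[\nu,\mu]$ with $t^b_\nu(1,\dots,\epsilon^{b-1})\ne0$. Since $b<p$, this is the alcove condition $\nu_1-\nu_b\le p-b$ [AP]. Theorem B(2) now gives the classification.

For the fusion rules, apply (12) to a union of two alphabets $y,y'$. It shows that the multiplicity of $T(\lambda'')$ in $T(\lambda)\otimes T(\lambda')$ is the coefficient of $l_{\lambda^T}(y)\,l_{\lambda'^T}(y')$ in $l_{\lambda''^T}(y,y')$.

For $\lambda''=[\nu'',\mu'']$, the last function factors as
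$$l_{\nu''^T}(y,y')\;s_{\mu''^T}(y^p,y'^p).$$
By the same rule, the first factor expands with the tilting multiplicities for $GL_b$. For weights in the alcove, these are the numbers $N_{\nu\nu'}^{\nu''}$ [AP]. The second factor expands with coefficients $c_{\mu\mu'}^{\mu''}$. Multiplying the expansions and using (13) gives the multiplicity $N_{\nu\nu'}^{\nu''}c_{\mu\mu'}^{\mu''}$. Theorem B(3) completes the proof. ∎
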